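# Norm-variation of commuting ergodic averages for $r>2^{n-2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that multiple ergodic averages for $n\ge3$ commuting transformations have bounded $r$-variation in $L^2$ for every $r>2^{n-2}$. The best previous range was $r>2^{n-1}$. For three transformations this gives every $r>2$, which is optimal up to the endpoint. We also prove finite norm-variation for Walsh's nilpotent polynomial averages.

## 1. Results

Let $T_1,\dots,T_n$ be commuting measure-preserving transformations of a $\sigma$-finite measure space $X$. Put
$$M_N\mathbf f=\frac1N\sum_{s=0}^{N-1}\prod_{j=1}^n f_j\circ T_j^s,\qquad 
\|M_N\mathbf f\|_{V_r(L^2)}=\sup_{J,\ N_0<\dots<N_J}\Big(\sum_{k=1}^J\|M_{N_k}\mathbf f-M_{N_{k-1}}\mathbf f\|_2^r\Big)^{1/r}.$$

Tao [T] proved norm convergence, and Avigad and Rute [AR] asked for quantitative bounds of this kind. To my knowledge, the best previous results are:

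- $n=1$, $r\ge2$: Jones, Ostrovskii and Rosenblatt [JOR].
- $n=2$, $r\ge 2$: Durcik, Kovač, Škreb and Thiele [DKST].
- $n=3$, $r>4$: Durcik, Slavíková and Thiele [DST], who left open whether all $r\ge2$ are allowed.
- $n\ge3$, $r>2^{n-1}$: van Doorn, Durcik, Roos, Slavíková and Thiele [vD].

We halve the exponent in the main theorem of [vD], under the same hypotheses.

**Theorem A.** *Let $n\ge3$ and $f_1,\dots,f_n\in L^{2n}(X)$. For $J\ge3$ and positive integers $N_0<\dots<N_J$,*
$$\sum_{k=1}^J\|M_{N_k}\mathbf f-M_{N_{k-1}}\mathbf f\|_2^2\le C_n\,J^{1-2^{3-n}}(\log J)^{2n+12}\prod_j\|f_j\|_{2n}^2. \tag{1}$$
*Consequently, $\|M_N\mathbf f\|_{V_r(L^2)}\le C_{n,r}\prod_j\|f_j\|_{2n}$ for every $r>2^{n-2}$.*

For $n=3$, the factor $J^{1/2}$ in [vD] becomes a power of $\log J$.

No $r<2$ is possible. To see this, let $T_1$ rotate $\mathbb T^J$ by $(10^{-k})_{k\le J}$, let $f_1=J^{-1/2}\sum_ke^{2\pi ix_k}$, and let $T_j=\mathrm{id}$ and $f_j=1$ for $j\ge2$. Then $\|f_1\|_{2n}\le C_n$, while each of the $J$ increments along $N_k=10^k$ has norm at least $J^{-1/2}/2$. We do not obtain the endpoint $r=2$ for $n=3$, and we do not claim optimality for $n\ge4$.

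Our second result concerns the averages whose convergence was proved by Walsh [W]. Let $T_1,\dots,T_q$ generate a nilpotent group of measure-preserving transformations of a probability space. Let $g_i(s)=T_1^{p_{1i}(s)}\cdots T_q^{p_{qi}(s)}$, where the $p_{ji}$ are integer-valued polynomials. Walsh showed that the system $(g_i)$ has a finite complexity $d$; the definition is recalled in Section 8.

**Theorem B.** *For real $f_i$ with $|f_i|\le1$, the averages $N^{-1}\sum_{s=1}^N\prod_i g_i(s)f_i$ have $V_r(L^2)$ seminorm at most $C_{d,r}$ for every $r>2^{d+1}$.*

**Method and credit.** The main step is $n=3$. After dualizing, we must bound a sum $\sum_k H_k$ of self-adjoint operators. We first estimate the *ordered* sums $\sum_{k_1<\dots<k_m}H_{k_m}\cdots H_{k_1}$ with $m\approx\log J$. These have a factored structure that can be propagated at polylogarithmic cost per step. We then recover $\sum_kH_k$ from $\prod_k(1+itH_k)$ by Markov's polynomial inequality.

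Formula (5) below is a form of Walsh's observation that dual functions are reducible at smaller scales [W]. Lemma 3 combines Klein's trace inequality with Rademacher–Menshov chaining, and is related to matrix Carleson embeddings with logarithmic loss [NPTV]. I recall the use of convex spectral functions of Gram matrices as multiscale energies from OpenAI's 2026 manuscripts on the triangular Hilbert transform, which I have not been able to consult. No result from those manuscripts or from [vD] is used.

Implicit constants depend only on $n$. We may assume that $J$ is large in terms of $n$.

## 2. A discrete model

Fix $c\in\mathbb Z$ and let $P=\{x\in\mathbb Z^{n+1}:x_0+\dots+x_n=c\}$. For $x\in\mathbb Z^{n+1}$, let $\pi_jx$ be the point of $P$ that agrees with $x$ outside coordinate $j$.

A function on $\mathbb Z^{n+1}$ that is independent of $x_j$ has the form $f\circ\pi_j$. We identify it with its restriction $f$ to $P$. In particular, $\sum_{x_j}(\cdots)$ denotes a function on $P$. Norms refer to counting measure on $P$, which is counting measure in any $n$ of the coordinates.

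Fix positive integers $\ell_J\mid\ell_{J-1}\mid\dots\mid\ell_0$ and put $[t]_k=\ell_k\lfloor t/\ell_k\rfloor$. A *$k$-interval* is a fibre of $[\cdot]_k$, and a *$k$-cell* is a product of $k$-intervals. Let $\mathsf E^j_k$ denote averaging in $x_j$ over $k$-intervals.

A *model of order $n$* consists of kernels
$$\Psi_k(x)=\chi_k(x_1,\dots,x_n)\,\kappa_k([x_0]_k+\dots+[x_n]_k),\qquad1\le k\le J,$$
with the following properties.

- The function $\chi_k$ is the indicator of a union of $k$-cells.
- The function $\kappa_k:\mathbb Z\to\mathbb R$ is finitely supported and constant on $k$-intervals, with $\sum\kappa_k=0$ and $\sum|\kappa_k|=1$.
- *Locality:* if $\Psi_k(x)\ne0$, then $x,\pi_0x,\dots,\pi_nx$ lie in one $(k-1)$-cell.

Thus $\sum_{x_j}|\Psi_k|\le1$ for each $j$, while $\sum_{x_0}|\Psi_k|=\chi_k$ and $\sum_{x_0}\Psi_k=0$. By Schur's test,
$$\Big\|\sum_{x_j}|\Psi_k(x)|f(\pi_ix)\Big\|_p\le\|f\|_p\qquad(i\ne j,\ 1\le p\le\infty). \tag{2}$$
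Define
$$\Delta_k(f_1,\dots,f_n)=\sum_{x_0}\Psi_k(x)\prod_{j=1}^nf_j(\pi_jx).$$

**Proposition 1.** *Let $n\ge3$. If $E_j\subset P$ are finite and $f_j$ are real with $|f_j|\le1_{E_j}$, then*
$$S:=\sum_{k=1}^J\|\Delta_k(f_1,\dots,f_n)\|_2^2\lesssim J^{1-2^{3-n}}(\log J)^{12}\prod_j|E_j|^{1/n}.$$

The proof occupies the rest of this section and Sections 3–6. By symmetry, assume $|E_1|\le\dots\le|E_n|$. By (2), $\|\Delta_k\|_2^2\le|E_1|$, so $S\le J|E_1|$. If also $S\le J^{-n}|E_n|$, a weighted geometric mean of these two bounds proves the proposition. We may therefore assume
$$S>J^{-n}|E_n|,\qquad S>C_0|E_1|\log J, \tag{3}$$
where $C_0$ is a large constant.

**Moving factors.** Let $\mathcal A_k(i,j)$ be the class of scalar or vector functions on $P$ that can be written in terms of $[p_i]_k$, $[p_j]_k$ and the remaining coordinates. These classes increase with $k$. By locality,
$$\phi\in\mathcal A_{k-1}(i,j),\quad\Psi_k(x)\ne0\quad\Longrightarrow\quad\phi(\pi_ix)=\phi(\pi_jx). \tag{4}$$

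**Unfolding.** Let $j\ge1$, and suppose that $\phi_0$ vanishes wherever $\chi_k$ does. Substituting $x_j=r-\sum_{i\ne j}[x_i]_k$ gives
$$\sum_{x_j}\Psi_k(x)\prod_{i\ne j}\phi_i(\pi_ix)=\sum_{r\in\mathbb Z}\kappa_k(r)\prod_{i\ne j}\phi_{i,r}, \tag{5}$$
where $\phi_{i,r}$ is $\phi_i(\pi_ix)$ after the substitution. We have $\phi_{i,r}\in\mathcal A_k(i,j)$, $\|\phi_{i,r}\|_\infty\le\|\phi_i\|_\infty$, and
$$\sum_r|\kappa_k(r)|\,\|\phi_{i,r}\|_2^2=\|\phi_i\|_2^2,\qquad\sum_r|\kappa_k(r)|\,\phi_{0,r}^2=\sum_{x_j}|\Psi_k(x)|\phi_0(\pi_0x)^2. \tag{6}$$

**A maximal inequality.** Let $F=1_{E_1}\circ\pi_1$. By (4),
$$|\Delta_k|\le\sum_{x_0}|\Psi_k|\,\mathsf E_k^0F\le\mathsf E^0_{k-1}F+\sum_{x_0}|\Psi_k|\,|\mathsf E^0_kF-\mathsf E^0_{k-1}F|.$$
Doob's inequality, (2), and orthogonality of martingale differences give
$$\big\|\max_k|\Delta_k|\big\|_2^2\lesssim|E_1|. \tag{7}$$

## 3. Choice of test functions

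For a sequence $h=(h_k)$ of functions on $P$ and $j\in\{1,2\}$, put
$$\alpha_k^j[h]=\mathsf E^j_k(h_k^2\circ\pi_0),\qquad\omega^j_k[h]=\sum_{x_j}|\Psi_k|\,h_k^2\circ\pi_0,\qquad\theta^j_k[h]=\sum_{x_j}|\Psi_k|\,\mathsf E^1_k\mathsf E^2_k(h_k^2\circ\pi_0).$$
Each has $\ell^1$ norm at most $\|h_k\|_2^2$. The first two belong to $\mathcal A_k(0,j)$. The function $\theta_k=\theta_k^1+\theta_k^2$ depends only on $[p_0]_k,[p_1]_k,[p_2]_k$ and $p_3,\dots,p_n$.

**Lemma 2.** *Assume (3). There are numbers $\gamma_1,\gamma_2\in[J^{-n},8J]$ and real functions $h_k,f_1',f_2'$, with $|h_k|\le|\Delta_k|$ and $|f_j'|\le|f_j|$, such that for $j=1,2$,*
$$\sum_k\omega_k^j[h]\le2\gamma_j,\qquad\sum_k\theta_k[h]\le3\min(\gamma_1,\gamma_2),\qquad\|f_j'\|_2^2\lesssim\Big(\frac{S|E_j|}{\gamma_j}\Big)^{1/2}, \tag{8}$$
*and*
$$\Lambda:=\sum_k\langle\Delta_k(f_1',f_2',f_3,\dots,f_n),h_k\rangle\gtrsim S/(\log J)^2. \tag{9}$$

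*Proof.* Let $g_k=\Delta_k(f_1,\dots,f_n)$ and
$$\Gamma_k^j=\sum_{l\le k}(\alpha^j_l+\omega^j_l+\theta_l)[g]\in\mathcal A_k(0,j).$$
These functions increase with $k$, are at most $4J$, and have $\ell^1$ norm at most $4S$.

Put $\gamma_0=S/|E_n|\in[J^{-n},J]$. Define the *class* of $t\ge0$ to be the least number $2^i\gamma_0$, with $i\ge0$, that is at least $t$. Only $O(\log J)$ classes occur.

At each point $p$, the class of $\Gamma^1$ or $\Gamma^2$ changes between $k-1$ and $k$ for only $O(\log J)$ indices $k$. By (7) and (3), these pairs $(k,p)$ contribute at most $S/2$ to $\sum_{k,p}g_k(p)^2$. Let $h_k$ be the restriction of $g_k$ to the set where $\Gamma_{k-1}^j$ and $\Gamma_k^j$ both have class $\gamma_j$, for $j=1,2$. By pigeonholing, we can choose the classes $\gamma_1,\gamma_2$ so that $\sum\|h_k\|_2^2\gtrsim S/(\log J)^2$.

Set $E_j'=E_j$ if $\gamma_j=\gamma_0$, and $E'_j=E_j\cap\{\Gamma^j_J>\gamma_j/2\}$ otherwise. Put $f_j'=f_j1_{E_j'}$. Then $|E_j'|\le\min(|E_j|,8S/\gamma_j)$, which gives the last bound in (8). By (4) applied to $\Gamma^j_{k-1}$, replacing $f_j$ by $f'_j$ does not change $\Delta_k$ on the support of $h_k$. This proves (9).

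On each $k$-interval in the $x_j$ direction, either $h_k\circ\pi_0$ vanishes or $\alpha_k^j[g]\le\gamma_j$. Hence $\alpha_k^j[h]\le\gamma_j$ everywhere. It follows that
$$\omega^j_k[h]\le\gamma_j,\qquad \theta_k[h]\le2\min(\gamma_1,\gamma_2).$$

Fix $p$, and let $k$ be the last index with $\omega_k^j[h](p)\ne0$, if there is one. There is $x$ with $\pi_jx=p$ and $\Psi_k(x)h_k(\pi_0x)\neq0$. Thus
$$\sum_{l<k}\omega_l^j[h](p)\le\Gamma_{k-1}^j(p)=\Gamma_{k-1}^j(\pi_0x)\le\gamma_j.$$
This proves the first bound in (8).

Similarly, let $k$ be the last index with $\theta_k[h](p)\neq0$. By locality, there is $p'$ in the same $(k-1)$-cell as $p$, with the same coordinates $3,\dots,n$, such that $h_k(p')\ne0$. Therefore $\sum_{l<k}\theta_l[h](p)\le\sum_{l<k}\theta_l[g](p')\le\min(\gamma_1,\gamma_2)$. This proves the second bound. ∎

From now on, $\omega_k^j$ and $\theta_k$ refer to this $h$. Note that $|h_k|\le\chi_k$.

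## 4. Decomposing a function of two variables

For a finite interval $L$, the space $L^2(L)$ carries *normalized* counting measure. We identify a function $Y$ from $L$ to a Euclidean space with the operator $\phi\mapsto\mathbb E_{w\in L}\phi(w)Y(w)$ on $L^2(L)$. Its squared Hilbert–Schmidt norm is $\mathbb E_L|Y|^2$. Composing this operator on the left with a linear map $V$ corresponds to the function $w\mapsto VY(w)$.

In particular, an $\mathcal H$-valued function on $L\times K$ is an operator $L^2(L)\to L^2(K;\mathcal H)$. The global norms $\|\cdot\|_2$ still use counting measure.

**Lemma 3.** *Let $\mathcal H$ be a Euclidean space, and let $G:\mathbb Z^2\to\mathcal H$ be finitely supported with $|G|\le M$. Let $0<\varepsilon\le M/e$ and $\mathcal L=\log(M/\varepsilon)$. There are finitely supported vector functions $u_0,\dots,u_J$, with $u_k(w,z)$ depending only on $w$ and $[z]_k$, and decompositions into finitely supported functions*
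$$G=\Pi_k+D_k+R_k\qquad(1\le k\le J)$$
*with the following properties. Write $u=(u_b)_b$ and $u_{<k}=(u_b)_{b<k}$.*

1. *We have $\|u\|_\infty\lesssim JM$ and $\|u\|_2\lesssim\sqrt{\mathcal L}\,(\log J)\|G\|_2$.*
2. *For each $(k-1)$-interval $L$ and $k$-interval $K$, there is a linear contraction $V_{L,K}$ into $L^2(K;\mathcal H)$ with $\Pi_k(w,\cdot)|_K=V_{L,K}u_{<k}(w,z)$ for $w\in L$, $z\in K$.*
3. *We have $\sum_k\|D_k\|_2^2\lesssim\mathcal L\|G\|_2^2$. Also $\mathbb E_{z\in K}|D_k(w,z)|^2\le4M^2$ for every $w$ and every $k$-interval $K$.*
4. *On each $k$-cell, $R_k$ has operator norm at most $\varepsilon$.*

*The target spaces of the $u_k$ do not depend on $G$.*

*Proof.* Put $\tau(t)=(\sqrt t-\varepsilon)_+$. For an $a$-interval $L$ and a $b$-interval $K$, write the polar decomposition of $G|_{L\times K}$ as $W_{L,K}\rho_{L,K}^{1/2}$. On $L\times K$, let $Y_{a,b}(w,z)\in L^2(L)\cong\mathbb R^{\ell_a}$ be the value at $w$ of the function representing $\tau(\rho_{L,K})$. Define $G_{a,b}$ by
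$$G_{a,b}(w,\cdot)|_K=W_{L,K}Y_{a,b}(w,z).$$
Then $Y_{a,b}(w,z)=W_{L,K}^*\big(G_{a,b}(w,\cdot)|_K\big)$. Also $|Y_{a,b}|\le M$, because $\tau(\rho_{L,K})$ is a contraction composed with $G|_{L\times K}$.

*First energy.* Let $\mathcal C_{a,b}$ be the closed convex set of $\ell^2$ functions with operator norm at most $\varepsilon$ on every such rectangle $L\times K$. The function $G-G_{a,b}$ is obtained by truncating singular values at $\varepsilon$, so it is the nearest point to $G$ in $\mathcal C_{a,b}$.

If $a\le a'$ and $b\le b'$, then $\mathcal C_{a',b'}\subset\mathcal C_{a,b}$: split the bilinear form on a rectangle into subrectangles and apply Cauchy–Schwarz. The projection inequality for convex sets therefore gives
$$\|G_{a',b'}-G_{a,b}\|_2^2\le\|G_{a',b'}\|_2^2-\|G_{a,b}\|_2^2. \tag{10}$$

*Second energy.* Let $\varphi(t)=t\log(t/\varepsilon^2)-t+\varepsilon^2$ for $t\ge\varepsilon^2$, and $\varphi(t)=0$ otherwise. This is a convex $C^1$ function, and for $s,t\ge0$,
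$$(\tau(s)-\tau(t))^2\le\varphi(s)-\varphi(t)-\varphi'(t)(s-t).$$
Indeed, the right side equals $\int_t^s(s-r)\varphi''(r)\,dr$. Replacing $s,t$ by their maxima with $\varepsilon^2$ does not increase it and leaves the left side unchanged. For $s,t\ge\varepsilon^2$, the inequality follows from $\log(s/t)\ge2(1-\sqrt{t/s})$.

Let $\rho',\rho$ be positive semidefinite matrices. Apply the scalar inequality to each pair of their eigenvalues, weighted by the squared inner product of the corresponding unit eigenvectors. This gives
$$\|\tau(\rho')-\tau(\rho)\|_{HS}^2\le\operatorname{tr}\big[\varphi(\rho')-\varphi(\rho)-\varphi'(\rho)(\rho'-\rho)\big].$$
Put $\Phi_{a,b}=\sum_{L,K}|L||K|\operatorname{tr}\varphi(\rho_{L,K})$. For $b\le b'$, the matrix $\rho_{L,K}$ is the average of $\rho_{L,K'}$ over the $b'$-intervals $K'\subset K$. The linear terms cancel on averaging, so
$$\|Y_{a,b'}-Y_{a,b}\|_2^2\le\Phi_{a,b'}-\Phi_{a,b}. \tag{11}$$
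The quantity $\Phi_{a,b}$ also increases with $a$. To see this, repeat the argument with $GG^*$ in place of $\rho=G^*G$. It has the same nonzero eigenvalues and averages under subdivision of $L$.

Thus $\mathcal E_k=\|G_{k,k}\|_2^2+\Phi_{k,k}$ is increasing. All eigenvalues above are at most $M^2$, so $0\le\mathcal E_k\le3\mathcal L\|G\|_2^2$.

*Chaining.* Let $a<b$. On a $b$-cell $L\times K$ contained in the $a$-cell $L'\times K'$, define
$$X_{a,b}=Y_{b,b}-W_{L,K'}^*W_{L',K'}Y_{a,a}.$$
Then $|X_{a,b}|\le2M$, and
$$X_{a,b}(w,z)=(Y_{b,b}-Y_{b,a})(w,z)+W_{L,K'}^*\big((G_{b,a}-G_{a,a})(w,\cdot)|_{K'}\big).$$
By (10) and (11), $\|X_{a,b}\|_2^2\le2(\mathcal E_b-\mathcal E_a)$.

Let $\nu=2+\log_2J$ and $u_0=\sqrt\nu\,Y_{0,0}$. For $b\ge1$, let $u_b$ be the tuple of the functions $\sqrt\nu\,X_{a,b}$ over all dyadic intervals $(a,b]\subset(0,J]$ with right endpoint $b$. The energy increments telescope at each dyadic length, which proves property 1.

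Decompose $(0,k]$ into dyadic intervals using the binary expansion of $k$. On each $k$-cell, this writes $Y_{k,k}$ as a sum of at most $\nu$ terms, each a contraction applied to $Y_{0,0}$ or to a distinct $X_{a,b}$ with $b\le k$. By Cauchy–Schwarz, $Y_{k,k}$ is a fixed contraction applied to $(u_b)_{b\le k}$ on that cell.

For a $(k-1)$-interval $L$ and a $k$-interval $K$, set
$$\Pi_k(w,\cdot)|_K=W_{L,K}Y_{k-1,k-1}(w,z),\qquad D_k=G_{k,k}-\Pi_k,\qquad R_k=G-G_{k,k}.$$
Properties 2 and 4 follow, as does the pointwise part of 3. Finally,
$$\|D_k\|_2\le\|G_{k,k}-G_{k-1,k}\|_2+\|Y_{k-1,k}-Y_{k-1,k-1}\|_2.$$
Hence $\|D_k\|_2^2\le2(\mathcal E_k-\mathcal E_{k-1})$, which proves the rest of 3. ∎

## 5. Proposition 1 for $n=3$

Define contractions on $\ell^2(P)$ by
$$A_kf=\sum_{x_2}\Psi_k(x)\,h_k(\pi_0x)\,f(\pi_1x)\,f_3(\pi_3x).$$
Then $\Lambda=\sum_k\langle A_kf_1',f_2'\rangle$. The adjoint $A_k^*$ is given by the same formula with the indices $1$ and $2$ exchanged.

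### 5.1. Propagating a factorization

For $j\in\{1,2\}$, call a sequence $(F_k)_{0\le k\le J}$ *$j$-factored* if it is given in the form
$$F_k=\sum_{b\le k}\langle u_b,v_{b,k}\rangle,\qquad u_b\in\mathcal A_b(j,3),\quad v_{b,k}\in\mathcal A_k(0,j).$$
The factors are finitely supported functions on $P$ with values in Euclidean spaces, and the inner products are pointwise. Put $v_{b,k}=0$ for $b>k$, and write
$$u=(u_b)_b,\qquad v_k=(v_{b,k})_b,\qquad v^*=\max_k|v_k|.$$
Then $\|F_k\|_1\le\|u\|_2\|v^*\|_2$.

**Lemma 4.** *Let $(F_k)$ be $1$-factored with $|u|\le M$, and let $0<\varepsilon\le M/e$. There is a $2$-factored sequence $(\tilde F_k)$ such that, for all $k$,*
$$\Big\|\sum_{l=1}^kA_lF_{l-1}-\tilde F_k\Big\|_2\le4\varepsilon J\|v^*\|_2,$$
*and whose factors satisfy*
$$\|\tilde u\|_\infty\lesssim JM,\qquad\|\tilde u\|_2\lesssim(\log J)\sqrt{\log(M/\varepsilon)}\,\|u\|_2,\qquad\|\tilde v^*\|_2\le4\sqrt{\gamma_1}\,\|v^*\|_2.$$
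*The same holds for $A_l^*$, with $1$ and $2$ exchanged.*

*Proof.* Put $G=(f_3u)\circ\pi_3$ and $q_l=(h_lv_{l-1})\circ\pi_0$. By (4),
$$A_lF_{l-1}=\sum_{x_2}\Psi_l(x)\,\langle G(x_0,x_1,x_2),q_l(x_1,x_2,x_3)\rangle.$$
Using $\sum_{x_0}|\Psi_l|=\chi_l$, then (4) and (8), we get
$$\sum_l\|q_l\|_2^2=\sum_l\sum_P\omega_l^1|v_{l-1}|^2\le2\gamma_1\|v^*\|_2^2. \tag{12}$$

For each fixed $x_1$, apply Lemma 3 to $G$ in the variables $(w,z)=(x_0,x_2)$. This gives $G=\Pi_l+D_l+R_l$ and vector functions that we call $u'_b$. They depend only on $x_0,x_1,[x_2]_b$, so $u_b'\in\mathcal A_b(2,3)$. We treat the three parts in turn.

*The part $R_l$.* Fix $x_1,x_3$. The map $q\mapsto\sum_{x_2}\Psi_l\langle R_l,q\rangle$ is a block matrix indexed by pairs of $l$-intervals. Its blocks have norm at most $\varepsilon\ell_l|\Psi_l|$, and these bounds have row and column sums at most $\varepsilon$. So this part has norm at most $\varepsilon\|q_l\|_2$. Summing in $l$ and using (12) gives the stated error.

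*The part $D_l$.* Its contribution is $\langle u_l'',v_l''\rangle$, where
$$u_l''=\big(|\Psi_l|^{1/2}D_l\big)_{x_2},\qquad v_l''=\big(\operatorname{sgn}(\Psi_l)|\Psi_l|^{1/2}q_l\big)_{x_2}.$$
Here $x_2$ has become a vector index, and only finitely many of its values occur. We have $u''_l\in\mathcal A_l(2,3)$ and $v_l''\in\mathcal A_l(0,2)$. Moreover,
$$|u_l''|\le2M,\qquad\|u_l''\|_2\le\|D_l\|_2,\qquad\|v_l''\|_2\le\|q_l\|_2.$$

*The part $\Pi_l$.* If $\chi_l(x_1,x_2,x_3)=1$, locality shows that $x_0\mapsto\Psi_l(x)$ is supported in a single $(l-1)$-interval $L$. This interval does not change as $x_2$ ranges over its $l$-interval $K$. Put
$$\beta_l(x_1,x_2,x_3)=V_{L,K}^*\big(q_l(x_1,\cdot,x_3)|_K\big),$$
and put $\beta_l=0$ where $\chi_l=0$. Then $\|\beta_l\|_2\le\|q_l\|_2$. By property 2 of Lemma 3 and then (4),
$$\sum_{x_2}\Psi_l\langle\Pi_l,q_l\rangle=\sum_{x_2}\Psi_l\langle u'_{<l}(\pi_3x),\beta_l\rangle=\langle u'_{<l},d_l\rangle,\qquad d_l:=\sum_{x_2}\Psi_l\beta_l.$$
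We have $d_l\in\mathcal A_l(0,2)$, and $\|d_l\|_2\le\|q_l\|_2$ by (2).

For fixed $x_1,x_3$, the function $d_l$ of $x_0$ is constant on $l$-intervals and has sum zero on each $(l-1)$-interval. Write $d_l=(d_{l,b})_b$, with $d_{l,b}=0$ for $b\ge l$. The $d_l$ are then vector-valued martingale differences, and Doob's inequality gives
$$\Big\|\max_k\Big|\sum_{l\le k}d_l\Big|\Big\|_2^2\le4\sum_l\|q_l\|_2^2.$$

Now take
$$\tilde u_b=(u_b',u_b''),\qquad\tilde v_{b,k}=\Big(\sum_{l\le k}d_{l,b},\ v_b''\Big)\quad(b\le k),$$
with $u_0''=v_0''=0$. The stated bounds follow from Lemma 3 and (12). ∎

### 5.2. The ordered product

On $\ell^2(P;\mathbb C^2)$, put
$$H_k=\begin{pmatrix}0&A_k^*\\A_k&0\end{pmatrix},\qquad\xi=(f_1',0),\qquad\xi'=(0,f_2').$$
Then $\Lambda=\sum_k\langle H_k\xi,\xi'\rangle$. By (4), $H_k$ commutes with multiplication by scalar functions in $\mathcal A_{k-1}(1,2)$.

Apply Cauchy–Schwarz first on each $k$-interval in $x_2$, and then with the weights $|\Psi_k|$. This gives
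$$|A_kf|^2\le\sum_{x_2}|\Psi_k|\,\mathsf E_k^2(h_k^2\circ\pi_0)\,|f(\pi_1x)|^2.$$
Summing, and arguing likewise for $A_k^*$, we obtain
$$\|H_k\zeta\|_2^2\le\sum_P\theta_k|\zeta|^2. \tag{13}$$

Set
$$m=\lceil16\log_2J\rceil,\quad\varepsilon=J^{-5m},\quad\gamma=\sqrt{\gamma_1\gamma_2},\quad B=C_1(\log J)^2,\quad t_0=(2B\sqrt\gamma)^{-1},$$
where $C_1$ is a large absolute constant. Note that $t_0\le J^{3/2}$. For real $|t|\le t_0$, let
$$U_k=(1+itH_J)\cdots(1+itH_{k+1}),\qquad U_J=1.$$

We claim that for every bounded nonnegative $\lambda\in\mathcal A_k(1,2)$,
$$\sum_P\lambda|U_k^*\xi'|^2\le e\sum_P\lambda|\xi'|^2. \tag{14}$$
Since $H_{k+1}$ is self-adjoint and commutes with $\sqrt\lambda$, (13) gives
$$\sum_P\lambda|U_k^*\xi'|^2\le\sum_P\lambda(1+t^2\theta_{k+1})|U_{k+1}^*\xi'|^2.$$
The new weight lies in $\mathcal A_{k+1}(1,2)$, so we may iterate. By (8), $t^2\sum_l\theta_l\le1$, and (14) follows.

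We use (14) with $\lambda=1$, and also with $\lambda$ the indicator of a set where $p_0,p_3$ are fixed and one of $p_1,p_2$ ranges over a $k$-interval. The average of $|U_k^*\xi'|^2$ on each such set is at most $e$. Since $\Psi_k$ is constant on $k$-cells, the vector $\zeta_k=H_kU_k^*\xi'$ satisfies
$$\|\zeta_k\|_\infty\lesssim1,\qquad\|\zeta_k\|_2\lesssim|E_3|^{1/2}. \tag{15}$$

### 5.3. The high-order terms are negligible

Let $Z_0(a,k)=1$ and
$$Z_j(a,k)=\sum_{a<k_1<\dots<k_j\le k}H_{k_j}\cdots H_{k_1}=\sum_{a<l\le k}H_lZ_{j-1}(a,l-1).$$
Expand $U_0$, and group the terms of degree at least $m$ by their $m$ smallest indices. This gives
$$\langle U_0\xi,\xi'\rangle=\mathsf p(t)+(it)^m\sum_{1\le a<k\le J}\langle Z_{m-2}(a,k-1)H_a\xi,\zeta_k\rangle, \tag{16}$$
where $\mathsf p(t)=\sum_{j<m}(it)^j\langle Z_j(0,J)\xi,\xi'\rangle$. In particular, $\mathsf p'(0)=i\Lambda$.

Fix $a$. By (5) and (6),
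$$H_a\xi=\sum_r\kappa_a(r)\,\phi_r\cdot(0,u^{(r)}v^{(r)}),$$
where $\phi_r\in\mathcal A_a(1,2)$, $u^{(r)}\in\mathcal A_a(2,3)$ and $v^{(r)}\in\mathcal A_a(0,2)$ are bounded by $1$, and
$$\sum_r|\kappa_a(r)|\,\|u^{(r)}\|_2^2\le|E_3|,\qquad\sum_r|\kappa_a(r)|\,\|v^{(r)}\|_2^2\le|E_3|. \tag{17}$$
The factor $\phi_r$ commutes with $Z_{m-2}(a,k-1)$.

The sequence $F_k=u^{(r)}v^{(r)}1_{k\ge a}$ is $2$-factored. Apply Lemma 4 to it $m-2$ times, alternately with $A_l^*$ and $A_l$, following the recursion for $Z_j$. Since $J$ is large, after $j$ steps we have $|u|\le J^{2j}$ and $\|v^*\|_2\le J^j\|v^{(r)}\|_2$. Thus $\log(M/\varepsilon)\lesssim(\log J)^2$ at every step.

Each step multiplies the bound for $\|u\|_2\|v^*\|_2$ by at most $B\sqrt{\gamma_2}$ or $B\sqrt{\gamma_1}$, alternately. The product of these $m-2$ factors is at most $2J(B\sqrt\gamma)^{m-2}$, because the ratio of $\gamma_1$ and $\gamma_2$ is at most $8J^4$.

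Let $e_j$ be the accumulated $\ell^2$ error after $j$ steps, maximized over $k$. Since each $H_l$ is a contraction,
$$e_0=0,\qquad e_{j+1}\le Je_j+4\varepsilon J^{j+1}\|v^{(r)}\|_2.$$
Consequently $Z_{m-2}(a,k-1)(0,u^{(r)}v^{(r)})=F'+F''$, where
$$\|F'\|_1\le2J(B\sqrt\gamma)^{m-2}\|u^{(r)}\|_2\|v^{(r)}\|_2,\qquad\|F''\|_2\le\varepsilon J^{2m}\|v^{(r)}\|_2.$$
By (15) and (17), the last term of (16) has absolute value at most
$$CJ^2t_0^m\big(J(B\sqrt\gamma)^{m-2}+\varepsilon J^{2m}\big)|E_3|\lesssim J^62^{-m}|E_3|\le J^{-10}|E_3|.$$

### 5.4. Conclusion

By (14) and (16),
$$\max_{|t|\le t_0}|\mathsf p(t)|\lesssim\|f_1'\|_2\|f_2'\|_2+J^{-10}|E_3|.$$
Markov's inequality for polynomials of degree at most $m$ states that $|\mathsf p'(0)|\le m^2t_0^{-1}\max_{|t|\le t_0}|\mathsf p(t)|$. Combining it with (8), (9) and (3) gives
$$\frac S{(\log J)^2}\lesssim(\log J)^4\Big(S^{1/2}(|E_1||E_2|)^{1/4}+J^{-6}S\Big).$$
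For large $J$, the last term is absorbed. Hence
$$S\lesssim(\log J)^{12}(|E_1||E_2|)^{1/2}\le(\log J)^{12}(|E_1||E_2||E_3|)^{1/3}.$$
This proves Proposition 1 for $n=3$. ∎

## 6. Proposition 1 for $n\ge4$

Assume the proposition for order $n-1$. Apply Lemma 2, and rename $f_2'$ as $f_2$. Put
$$\phi_k=\sum_{x_1}\Psi_k(x)h_k(\pi_0x)\prod_{j\ge2}f_j(\pi_jx),\qquad\text{so that}\quad\Lambda=\Big\langle f_1',\sum_k\phi_k\Big\rangle.$$

Fixing $x_1$ in a model of order $n$ produces a model of order $n-1$. The induction hypothesis and Hölder's inequality in $x_1$ show that, whenever $|b_j|\le1_{E_j}$,
$$\sum_l\|\Delta_l(1,b_2,\dots,b_n)\|_2^2\le\mathcal K:=CJ^{1-2^{4-n}}(\log J)^{12}\prod_{j\ge2}|E_j|^{1/(n-1)}. \tag{18}$$

By (5), $\phi_k=\sum_r\kappa_k(r)v_{k,r}\prod_{j\ge2}u_{j,k,r}$, with $v_{k,r}\in\mathcal A_k(0,1)$, $u_{j,k,r}\in\mathcal A_k(1,j)$ and $|u_{j,k,r}|\le1$. For $l>k$, (4) gives
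$$\langle\phi_k,\phi_l\rangle=\sum_r\kappa_k(r)\big\langle h_lv_{k,r},\Delta_l(1,f_2u_{2,k,r},\dots,f_nu_{n,k,r})\big\rangle.$$
By Cauchy–Schwarz, (18), (6) and (8),
$$\sum_{k<l}|\langle\phi_k,\phi_l\rangle|\le(J\mathcal K)^{1/2}\Big(\sum_l\sum_Ph_l^2\sum_{k<l}\omega_k^1\Big)^{1/2}\le(2J\mathcal K\gamma_1S)^{1/2}.$$

For the diagonal terms, $\phi_k^2\le\omega_k^1\lambda_k$, where $\lambda_k=\sum_{x_1}|\Psi_k|1_{E_2}(\pi_2x)$. We have $\|\lambda_k\|_2^2\le|E_2|\le\mathcal K$ and $\sum_k\|\omega_k^1\|_2^2\le2\gamma_1S$. So $\sum_k\|\phi_k\|_2^2$ is also at most $(2J\mathcal K\gamma_1S)^{1/2}$.

It follows from (8) and (9) that
$$\frac{S^2}{(\log J)^4}\lesssim\|f_1'\|_2^2\,(J\mathcal K\gamma_1S)^{1/2}\lesssim S\,(J\mathcal K|E_1|)^{1/2}.$$
Therefore
$$S\lesssim J^{1-2^{3-n}}(\log J)^{10}|E_1|^{1/2}\prod_{j\ge2}|E_j|^{1/(2n-2)}.$$
Since $E_1$ is the smallest set, the product of the set sizes is at most $\prod_j|E_j|^{1/n}$. This completes the proof of Proposition 1. ∎

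## 7. Proof of Theorem A

### 7.1. Separating the scales

Write $\nabla\psi(s)=\psi(s+1)-\psi(s)$. Call a family $(\psi_k)_{k\ge1}$ of at most $J$ real functions on $\mathbb Z$ *admissible* if there are integers $\ell_0,\ell_1,\dots$, all powers of two, such that
$$\ell_k\le\frac{\ell_{k-1}}J,\quad\operatorname{supp}\psi_k\subset\Big[1,\frac{\ell_{k-1}}J\Big],\quad\sum\psi_k=0,\quad\|\psi_k\|_1\le1,\quad\ell_k\|\nabla\psi_k\|_1\le\frac1J.$$
Let $\sigma_N=N^{-1}1_{\{1,\dots,N\}}$.

**Lemma 5.** *Let $N_0<\dots<N_J$. Apart from kernels of $\ell^1$ norm at most $2/J$, the kernels $\sigma_{N_k}-\sigma_{N_{k-1}}$ can be divided into groups indexed by dyadic $\delta\in(1/J,1]$ with the following property. After division by $2\delta$, each group is a union of $O(\delta^{-1}\log J)$ admissible families and $O(\delta^{-1}\log J)$ single kernels of $\ell^1$ norm at most $1$.*

*Proof.* For a consecutive pair $N'<N$, we have $\|\sigma_N-\sigma_{N'}\|_1=2(1-N'/N)$. Group the pairs by $\delta/2<1-N'/N\le\delta$. If $\delta>1/J$, then $\psi=(\sigma_N-\sigma_{N'})/(2\delta)$ satisfies $\|\psi\|_1\le1$ and $\|\nabla\psi\|_1\le2J/N'$. Also $N/N'\ge e^{\delta/2}$.

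Let $q=\lceil C\delta^{-1}\log J\rceil$. Set aside the $q$ lowest pairs of the group, and split the others by their position in the group modulo $q$. List each class in decreasing order as $(N_{(k)}',N_{(k)})$. For a suitable $C$, we have $N_{(k)}'\ge J^4$ and $N_{(k+1)}\le J^{-4}N'_{(k)}$.

Take $\ell_k$ to be the largest power of two not exceeding $N_{(k)}'/(2J^2)$, and take $\ell_0$ sufficiently large. The class is then admissible. ∎

### 7.2. A restricted estimate on $\mathbb Z^n$

For $f_j:\mathbb Z^n\to\mathbb R$ with $|f_j|\le1_{E_j}$, put
$$\mathcal D_\psi(y)=\sum_s\psi(s)\prod_jf_j(y+se_j).$$
Let $(\psi_k)$ be admissible. We claim that $\sum_k\|\mathcal D_{\psi_k}\|_2^2$ satisfies the bound of Proposition 1.

Take $c=0$ and identify $P$ with $\mathbb Z^n$ by dropping coordinate $0$. With $\Sigma x=x_0+\dots+x_n$,
$$\mathcal D_{\psi_k}=\sum_{x_0}\psi_k(-\Sigma x)\prod_jf_j(\pi_jx).$$
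Let $\kappa_k$ be the average of $t\mapsto\psi_k(-t)$ over $k$-intervals. Then
$$\Big|\psi_k(-\Sigma x)-\kappa_k\Big(\sum_i[x_i]_k\Big)\Big|\le\sum_{|s|\le(n+1)\ell_k}|\nabla\psi_k(s-\Sigma x)|.$$
Replacing the first kernel by the second therefore changes $\mathcal D_{\psi_k}$ by $O(J^{-1}\min_j|E_j|^{1/2})$ in $\ell^2$.

Let $\chi_k$ select those $k$-cells of $\mathbb Z^n$ on which all $n+1$ coordinates of every point of $P$ have distance greater than $(n+3)\ell_{k-1}/J$ from $\ell_{k-1}\mathbb Z$. The new kernel is supported where $|\Sigma x|\le(n+3)\ell_{k-1}/J$, so locality holds after multiplication by $\chi_k$.

The set $\{\chi_k=0\}$ is $\ell_0$-periodic and has density $O(1/J)$. By averaging over common translations of the $f_j$, we may assume
$$\sum_k\|(1-\chi_k)\mathcal D_{\psi_k}\|_2^2\lesssim J^{-1}\sum_k\|\mathcal D_{\psi_k}\|_2^2\le\min_j|E_j|.$$
Rescaling a nonzero $\kappa_k$ to have $\ell^1$ norm $1$ only increases $|\Delta_k|$. Zero or missing kernels are represented by $\chi_k=0$. The claim now follows from Proposition 1.

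For the coordinate shifts on $\mathbb Z^n$, write
$$Q\mathbf f=\Big(\sum_k|M_{N_k}\mathbf f-M_{N_{k-1}}\mathbf f|^2\Big)^{1/2}.$$
Averaging over $1,\dots,N$ instead of $0,\dots,N-1$ only translates the $f_j$. We use Lemma 5, the claim for its admissible families, and the bound $\|\mathcal D_\psi\|_2^2\le\|\psi\|_1^2\min_j|E_j|$ for all other kernels. Since $\sum_\delta\delta^2\cdot\delta^{-1}\log J\lesssim\log J$, we obtain
$$\|Q\mathbf f\|_2\lesssim\mathcal B\prod_j|E_j|^{1/(2n)},\qquad\mathcal B^2:=J^{1-2^{3-n}}(\log J)^{13}. \tag{19}$$

### 7.3. General functions

Hölder's and Minkowski's inequalities give $\|Q\mathbf f\|_p\le2J\prod_j\|f_j\|_{p_j}$ whenever $1/p=\sum_j1/p_j\le1$. Combine this with (19) by log-convexity of norms, giving it weight $1/\log J$. For $|f_j|\le1_{E_j}$ and $|\delta_j|\le(2n\log J)^{-1}$, this yields
$$\|Q\mathbf f\|_p\lesssim\mathcal B\prod_j|E_j|^{1/(2n)+\delta_j},\qquad\frac1p=\frac12+\sum_j\delta_j. \tag{20}$$

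Now let the $f_j$ be real and finitely supported, with $\|f_j\|_{2n}=1$. Put $E_j(s)=\{2^{s-1}<|f_j|^{2n}\le2^s\}$, so that $\sum_s2^s|E_j(s)|\le2$. For $a\in\mathbb Z^n$, define
$$Q_a=Q\big((f_j1_{E_j(a_j)})_j\big),\qquad\mu(a)=\sum_j2^{a_j}|E_j(a_j)|,\qquad d(a)=\max_ja_j-\min_ja_j.$$
Then $Q\mathbf f\le\sum_aQ_a$, and (20) gives $\|Q_a\|_p\lesssim\mathcal B\,2^{-\sum_j\delta_ja_j}\mu(a)^{1/p}$.

Let $\delta=(4n\log J)^{-1}$. Form $(\delta_j)$ by adding $\delta$ at an index where $a_j$ is maximal, $-\delta$ at an index where it is minimal, and $\pm\delta$ at index $1$. Then
$$\frac1p=\frac12\pm\delta,\qquad\sum_j\delta_ja_j=\delta d(a)\pm\delta a_1.$$
Choosing opposite signs for $a$ and $b$, Hölder's inequality gives
$$\langle Q_a,Q_b\rangle\lesssim\mathcal B^2\,2^{-\delta(d(a)+d(b)+|a_1-b_1|)}\big(\mu(a)+\mu(b)\big).$$
With one coordinate of $(a,b)$ fixed, the exponential factor sums to $O(\delta^{1-2n})$. Hence $\|Q\mathbf f\|_2^2\lesssim\mathcal B^2(\log J)^{2n-1}$. This is (1) on $\mathbb Z^n$. Complex functions are split into real and imaginary parts.

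### 7.4. Transference and variation

We use Calderón's transference argument. For $x\in X$ and $y\in[0,R+N_J)^n\cap\mathbb Z^n$, put $F_j(y)=f_j(T_1^{y_1}\cdots T_n^{y_n}x)$, and put $F_j=0$ elsewhere. For $y\in[0,R)^n$ and $N\le N_J$,
$$M_N\mathbf F(y)=M_N\mathbf f(T_1^{y_1}\cdots T_n^{y_n}x).$$
Apply (1) to $\mathbf F$, integrate in $x$, and use Hölder's inequality. This gives (1) on $X$ with an extra factor $(1+N_J/R)^n$. Now let $R\to\infty$.

Finally, normalize $\|f_j\|_{2n}=1$ and take any increasing sequence $(N_k)$. Its $s$ largest increments are increments of a subsequence with at most $2s$ terms. By (1), the $s$-th largest increment has norm
$$O\big(s^{-2^{2-n}}\log^{n+6}(s+2)\big).$$
This sequence belongs to $\ell^r$ for $r>2^{n-2}$. Theorem A follows. ∎

## 8. Proof of Theorem B

We recall the definitions of [W, §3]. Two systems of group-valued sequences are *equivalent* if they consist of the same sequences. For $m\ge1$, put $\langle g|h\rangle_m(s)=g(s)g(s+m)^{-1}h(s+m)$. The *$m$-reduction* of $(g_1,\dots,g_j)$ is
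$$\big(g_1,\dots,g_{j-1},\langle g_j|1\rangle_m,\langle g_j|g_1\rangle_m,\dots,\langle g_j|g_{j-1}\rangle_m\big).$$
A system has complexity $0$ if it is equivalent to $(1)$. It has complexity at most $d$ if it is equivalent to a system all of whose reductions have complexity at most $d-1$. By [W, §4], the systems in Theorem B have finite complexity.

Fix an admissible family $(\psi_k)$, and put $\mathcal D_k=\sum_s\psi_k(s)\prod_ig_i(s)f_i$. Let $s_d$ be the supremum of $\sum_k\|\mathcal D_k\|_1$ over all systems of complexity at most $d$ and all real $f_i$ bounded by $1$. Then $s_0=0$.

Let $d\ge1$. Passing to an equivalent system only permutes or merges the functions, or inserts factors $1$. So we may assume that every reduction has complexity at most $d-1$. Put $h_k=\operatorname{sgn}\mathcal D_k$ and
$$\phi_k=\sum_s\psi_k(s)\,g_j(s)^{-1}\Big(h_k\prod_{i<j}g_i(s)f_i\Big).$$
Then $|\phi_k|\le1$ and $\sum_k\|\mathcal D_k\|_1=\langle f_j,\sum_k\phi_k\rangle\le\|\sum_k\phi_k\|_2$. For $k<l$,
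$$\langle\phi_k,\phi_l\rangle=\sum_{m,s}\psi_k(s+m)\psi_l(s)\int h_l\cdot\big(\langle g_j|1\rangle_m(s)h_k\big)\prod_{i<j}\big(g_i(s)f_i\big)\big(\langle g_j|g_i\rangle_m(s)f_i\big),$$
where $\langle\cdot|\cdot\rangle_m$ is defined by the same formula for all $m\in\mathbb Z$.

On the support of $\psi_l$ we have $1\le s\le\ell_k$. Replacing $\psi_k(s+m)$ by $\psi_k(m)$ therefore costs at most $1/J$, and it leaves only $m\ge1$. For fixed $k$ and $m$, the sums in $s$ are then averages for the $m$-reduction. Their total contribution over $l$ is at most $s_{d-1}$. Hence
$$s_d^2\le2J+2Js_{d-1},$$
and induction gives $s_d\le4J^{1-2^{-d}}$.

By Lemma 5, the $L^1$ norms of any $J$ consecutive increments of the averages sum to $O(J^{1-2^{-d}}(\log J)^2)$. The increments are bounded by $2$, so the same bound holds for their squared $L^2$ norms. The rearrangement argument of Section 7.4 now gives bounded $r$-variation for $r>2^{d+1}$. ∎
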